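\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z} \def\R{\mathbb R} \def\Q{\mathbb Q}
\def\lk{{\rm lk}} \def\st{{\rm st}} \def\ad{{\rm ad}} \def\pc{{\rm pc}}
\def\Aut{{\rm Aut}} \def\Out{{\rm Out}} \def\FR{{\rm FR}} \def\GL{{\rm GL}}
\def\sm{\setminus} \def\EE{\mathcal E} \def\fa{\mathfrak a}

\title{On the automorphism groups of even Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Artin group is even if all its defining relations have the form $(st)^n=(ts)^n$.
We prove that, for every finitely generated even Artin group $A$, the groups $\Aut(A)$ and $\Out(A)$ are finitely presented, and indeed of type $F_\infty$.
A finite index subgroup of $\Aut(A)$ is generated by twists, transvections and an explicit arithmetic group.
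The automorphisms that send each standard generator to a conjugate of itself are exactly the products of twists.
As an application we characterize the defining graphs for which $\Out(A)$ is finite.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $M=(m_{s,t})_{s,t\in S}$ be a Coxeter matrix over a finite set $S$.
Throughout the paper $M$ is \emph{even}, meaning that each off-diagonal entry, or \emph{label}, is an even integer or $\infty$.
The corresponding \emph{even Artin group} is
\[
A=A[M]=\langle S\mid (st)^n=(ts)^n \text{ whenever } m_{s,t}=2n\rangle\,.
\]
It is \emph{right-angled} if all labels are $2$ or $\infty$.
For $X\subset S$, let $A_X$ be the subgroup generated by $X$, and let $X^\perp$ be the set of $t\in S\sm X$ such that $m_{s,t}=2$ for all $s\in X$.
Let $\Gamma$ be the graph on $S$ whose edges are the pairs with finite label.
We write $\lk(s)$ for the set of neighbors of $s$ in $\Gamma$, and $\st(s)=\lk(s)\cup\{s\}$.

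To understand the isomorphisms in a family of groups, one has to say which groups are isomorphic, and in how many ways.
For even Artin groups the first question was raised by Blasco-Garc\'ia--Paris \cite{BP}, who conjectured that $A[M]$ determines $M$ and proved this for certain sets of labels (see also Escart\'in Ferrer--Leoni--Mart\'inez P\'erez \cite{ELM}).
The present paper deals with the second question, that is, with the group $\Aut(A)$.

For right-angled Artin groups, a finite generating set of $\Aut(A)$ was proposed by Servatius \cite{Ser} and established by Laurence \cite{Lau}.
Day \cite{Day} found a finite presentation, and Day--Wade \cite{DW} proved that $\Out(A)$ virtually has a finite classifying space.
See Escalier--Horbez \cite{EH} for graph products.
For other Artin groups, the results in the literature mostly concern particular spherical or affine diagrams, as in Charney--Crisp \cite{CC}, or subfamilies of large type, as in Crisp \cite{Cri}, Vaskou \cite{Vas}, Huang--Osajda--Vaskou \cite{HOV} and Jones \cite{Jon}.
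Groups of large type are two-dimensional and have no commuting generators.
Even Artin groups can have any dimension, and they mix the flexibility of the right-angled case with the rigidity of the large type case.
To our knowledge, the literature does not settle even the finite generation of $\Aut(A)$ for this family.

We need three kinds of automorphisms.
An edge of $\Gamma$ is \emph{heavy} if its label is at least $4$.
A vertex is \emph{heavy} if it lies on a heavy edge, and \emph{light} otherwise.
A \emph{block} is a singleton or a heavy edge.
We set $z_E=s$ if $E=\{s\}$, and $z_E=(st)^n$ if $E=\{s,t\}$ has label $2n$.
The element $z_E$ commutes with the set $\st_2(E)=E\cup E^\perp$.
\begin{itemize}
\item[(a)]
Let $E$ be a block and $D$ a union of connected components of $\Gamma\sm\st_2(E)$.
The associated \emph{twist} conjugates the elements of $D$ by $z_E$ and fixes the other generators.
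\item[(b)]
Let $s$ be a light vertex and $E$ a block with $s\notin E$ and $\lk(s)\subset\st_2(E)$.
The associated \emph{transvections} send $s$ to $sz_E$ or to $z_Es$ and fix the other generators.
\item[(c)]
An automorphism is \emph{locally central} if it multiplies each $s\in S$ by an element of the center of $A_{\st(s)}$.
These automorphisms form an explicit arithmetic group (see Lemma \ref{lem6_4}), which contains the inversions of the light vertices.
\end{itemize}

We prove that, for every even Coxeter matrix, these automorphisms generate a subgroup of finite index of $\Aut(A)$ (see Theorem \ref{thm6_1}), and that $\Aut(A)$ and $\Out(A)$ are of type $F_\infty$, hence finitely presented (see Theorem \ref{thm6_2}).
The automorphisms which send each generator to a conjugate of itself are generated by the twists alone (see Corollary \ref{corl5_2}).
It follows that the finiteness of $\Out(A)$ can be read from $M$ (see Corollary \ref{corl6_3}).
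We do not determine the finitely many remaining cosets.
They include the symmetries of $M$ and, for the affine type $\widetilde C_2$, automorphisms coming from a mapping class group \cite{CC}.

In Section \ref{sec2} we show that $A$ acts on two-dimensional CAT(0) complexes with parabolic stabilizers, whatever the dimension of $A$, and we compute centralizers.
These complexes are relative Artin complexes in the sense of Huang \cite{Hua}.
In Section \ref{sec3} we find the images of the heavy edges under an automorphism.
In Section \ref{sec4} we prove that an automorphism which is inner on each pair of generators is inner, by an argument on triangles in the spirit of \cite{Vas}.
Section \ref{sec5} treats conjugating automorphisms.
There we restrict to a minimal invariant parabolic subgroup, as in Day--Wade \cite{DW} and in Fioravanti's proof of the twist conjecture for Coxeter groups \cite{Fio2}, where the device of adding edges to $\Gamma$ also appears.
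The main difficulty is to extend twists from that subgroup to $A$.
In Section \ref{sec6} we correct the generators class by class, following Laurence's scheme, and prove the main theorems.
Section \ref{sec7} contains two examples.

\section{Parabolic subgroups and coset complexes}\label{sec2}

We write $C(\cdot)$, $N(\cdot)$ and $Z(\cdot)$ for centralizers, normalizers and centers, and $\ad(g)$ for the map $h\mapsto ghg^{-1}$.
Braces around singletons are often omitted.
We have $H_1(A)=\Z^S$, and $\chi_s:A\to\Z$ denotes the exponent sum of $s$.
A subset of $S$ is \emph{irreducible} if it has no partition into two nonempty parts $X,Y$ with $Y\subset X^\perp$.
The group $A$ has a finite classifying space by Charney \cite{Cha} and Charney--Davis \cite{CD}, so it is torsion free.

Killing $S\sm X$ defines a retraction $\rho_X:A\to A_X$, and $A_X$ is the Artin group of the submatrix indexed by $X$.
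A conjugate of $A_X$ is a \emph{parabolic subgroup of type $X$}.
The following facts are obtained by applying $\rho_X$.
\begin{itemize}
\item[(R1)]
$A_X\cap gA_Yg^{-1}\subset\rho_X(g)A_{X\cap Y}\rho_X(g)^{-1}$. In particular $A_X\cap A_Y=A_{X\cap Y}$.
\item[(R2)]
If $g$ conjugates a subset of $A_X$ into $A_X$, then $\rho_X(g)$ has the same effect on this subset.
So a parabolic subgroup contained in $A_X$ is parabolic in $A_X$, and it equals $A_X$ if it has type $X$.
\item[(R3)]
$N(A_X)=A_X\times K_X$, where $K_X=C(A_X)\cap\ker\rho_X$.
\item[(R4)]
If an automorphism and its inverse both map $A_X$ into conjugates of $A_X$, then they map it onto conjugates. This follows from (R2).
\end{itemize}
If $E=\{s,t\}$ is a heavy edge with label $2n$, then $A_E/\langle z_E\rangle=\langle t\rangle*\langle st\rangle\simeq\Z*\Z/n\Z$.
Nontrivial elements of this free product have cyclic centralizers.
Hence $Z(A_E)=\langle z_E\rangle$, and the centralizer of $s^k$ in $A_E$ is $\langle s,z_E\rangle$ for $k\ne0$.
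Two elements of $A_E$ commute as soon as their images in the quotient do, because $\langle z_E\rangle$ embeds in $H_1$.

Let $Y\subset S$ and $w\in S\sm Y$, and let $E_w$ be the irreducible component of $Y\cup w$ containing $w$.
We say that $w$ is \emph{attached} to $Y$ if $E_w$ is a block.
We then set $k_w=z_{E_w}\rho_Y(z_{E_w})^{-1}$, which lies in $K_Y\cap z_{E_w}Z(A_Y)$.
This section establishes the two theorems below.

\begin{thm}\label{thm2_1}
Let $Y\subset S$ and $s\in S$.
\begin{itemize}
\item[(1)]
$Z(A_Y)$ is free abelian on the $z_E$, where $E$ runs over the irreducible components of $Y$ that are blocks.
\item[(2)]
$K_Y$ is an even Artin group on the generators $k_w$, with $w$ attached to $Y$.
The label of $\{k_w,k_{w'}\}$ is $m_{w,w'}$ if $w,w'\in Y^\perp$, it is $2$ if $E_w$ and $E_{w'}$ are distinct irreducible components of $Y\cup\{w,w'\}$, and it is $\infty$ otherwise.
\item[(3)]
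$C(s)\cap A_{S\sm s}=A_{s^\perp}$.
\end{itemize}
\end{thm}

So $C(A_Y)=Z(A_Y)\times K_Y$ is generated by the $z_E$ such that $Y\subset\st_2(E)$.
In particular $C(s)\subset A_{\st(s)}$, and for $p\notin Y$ we have
\begin{equation}\label{eq2_1}
C(A_Y)\cap A_{Y\cup p}\subset Z(A_Y)\,Z(A_{Y\cup p})\,.
\end{equation}

\begin{thm}\label{thm2_2}
Any intersection of parabolic subgroups is parabolic.
The smallest parabolic subgroup $\pc(x)$ containing an element $x$ satisfies $\pc(x^n)=\pc(x)$ for $n\ne0$.
\end{thm}

The first assertion is due to Antol\'in--Foniqi \cite{AF} for even groups of type FC, and is announced for all Artin groups in \cite{OAI}.
We give a short independent proof, modeled on Cumplido--Martin--Vaskou \cite{CMV}.
Note the following consequence:
\begin{equation}\label{eq2_2}
\begin{gathered}
\text{if $g\in A_Y$ and $\chi_y(g)\ne0$ for all $y\in Y$,}\\
\text{then $\pc(g)=A_Y$ and $C(g)\subset A_Y\times K_Y$.}
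\end{gathered}
\end{equation}
For instance, $C(z_E)=N(A_E)=A_{\st_2(E)}$ for every heavy edge $E$.

For $X\subset S$, let $\Delta(S,X)$ be the simplicial complex whose simplices are the cosets $gA_{S\sm J}$ with $\emptyset\ne J\subset X$.
The vertex $gA_{S\sm u}$ has \emph{type} $u$, and we set $v_u=A_{S\sm u}$.
The link of $v_u$ is $\Delta(S\sm u,X\sm u)$.
If $|X|=3$, then $A$ is the colimit of the groups $A_{S\sm J}$, so $\Delta(S,X)$ is simply connected \cite[Chapter II.12]{BH}.

\begin{lem}\label{lem2_3}
Let $s\ne t$ and $m=m_{s,t}$.
The graph $\Delta(S,\{s,t\})$ has no cycle of length less than $2m$.
If $4\le m<\infty$, then each cycle of length $2m$ lies in a translate of the subgraph formed by the edges $hA_{S\sm\{s,t\}}$ with $h\in A_{\{s,t\}}$.
\end{lem}

\begin{proof}
If $m=\infty$ the graph is a Bass--Serre tree, and if $m=2$ it suffices to note that it is simple and bipartite.
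Assume that $4\le m<\infty$ and argue by induction on $|S|$.
If $S=\st_2(\{s,t\})$, then the subgraph of the statement is the whole graph, and its girth is $2m$ by Appel--Schupp \cite[Lemma 6]{AS}.
Otherwise we may choose $u\notin\{s,t\}$ with, say, $m_{t,u}\ge4$.

A cycle of length $\ell$ bounds a reduced disc diagram in $\Delta(S,\{s,t,u\})$.
Give its triangles the angle $\pi/4$ at the vertices of types $s$ and $u$, and $\pi/2$ at those of type $t$.
By induction, interior vertices of types $s$, $t$, $u$ lie in at least $8$, $4$, $2m$ triangles, respectively.
So they have nonpositive curvature.
There is at least one vertex of type $u$, it is interior, and its curvature is at most $2\pi-m\pi/2$.
Each boundary vertex lies in at least two triangles, so its curvature is at most $\pi/2$ for type $s$ and at most $0$ for type $t$.
The Gauss--Bonnet formula gives $2\pi\le2\pi-m\pi/2+\ell\pi/4$, that is, $\ell\ge2m$.

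If $\ell=2m$, each boundary vertex lies in exactly two triangles.
Then the cycle lies in the link of a single vertex of type $u$, and we conclude by induction.
\end{proof}

A \emph{triple} will mean an irreducible subset $X=\{s,t,u\}$ with three elements.
If $S$ is irreducible and $|S|\ge3$, then each vertex, and each pair whose label is not $2$, lies in a triple.
We make each $2$-cell of $\Delta(S,X)$ a triangle with angle $\pi/m_{s,t}$ at its vertex of type $u$, and similarly at the other vertices, using $\pi/6$ for an infinite label.
This triangle is Euclidean if the labels are $2,4,4$, in which case we call $X$ \emph{Euclidean}, and it is hyperbolic otherwise.
By Lemma \ref{lem2_3} and the link condition \cite[Chapter II.5]{BH}, the complex is CAT(0), and it is CAT($-1$) unless $X$ is Euclidean.
Each element of $A$ is elliptic or hyperbolic \cite{Bri}, and fixed sets are convex subcomplexes.

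An \emph{$s$-edge} is an edge with no vertex of type $s$.
Since $\chi_s$ vanishes on the stabilizers of vertices of type $s$, the fixed set of a conjugate of $s\in X$ is a tree made of $s$-edges.
In particular, $v_u$ is the only point fixed by both $s$ and $t$.

\begin{lem}\label{lem2_4}
Let $X$ be a Euclidean triple and $F$ a convex subcomplex of $\Delta(S,X)$.
Assume that $F$ is a flat plane, or a flat triangle in which each corner lies in a single $2$-cell and each side is fixed by a conjugate of an element of $X$.
Then the map $\Delta(S,X)\to\Delta(X,X)$ induced by $\rho_X$ is isometric on $F$.
\end{lem}

\begin{proof}
An edge shared by two $2$-cells of $F$ has an endpoint $v$ at which the cells have angle $\pi/4$, and $v$ is not a corner.
If $v$ is interior, its link in $F$ is a cycle of length $8$.
Otherwise this link is a path of length $4$ whose ends are fixed by an element fixing no $2$-cell, and the path and its image under that element form a cycle of length $8$.
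By Lemma \ref{lem2_3} our map is injective on the cycle, so it does not identify the two cells.
Hence the links of $F$ are immersed in graphs of girth at least $2\pi$.
Therefore geodesics of $F$ are mapped to local geodesics, which are geodesics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2_1}]
Let $g\in C(s)\cap A_{S\sm s}$ and $t\notin\st_2(s)$.
The edges of $\Delta(S,\{s,t\})$ represented by $1,g,gs=sg,s$ form a closed path of length $4$.
It backtracks by Lemma \ref{lem2_3}, so $g\in A_{S\sm\{s,t\}}$.
This proves (3).

For (1) we may take $Y=S$.
Both (1) and (2) reduce to the irreducible case and are clear for $|S|\le2$.
So let $S$ be irreducible with $|S|\ge3$.
For each triple $\{s,t,u\}$, a central element preserves the common fixed set $\{v_u\}$ of $s$ and $t$.
Hence it lies in every $A_{S\sm u}$ and is trivial.
This proves (1).

We prove (2) by induction on $|S|$, the case $Y=S$ being trivial.
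Choose a triple $X\not\subset Y$, and let $\Phi$ be the fixed set of $A_Y$ in $\Delta(S,X)$.
If $gA_{S\sm J}$ is a simplex of $\Phi$, then $J\cap Y=\emptyset$, and $g\rho_{S\sm J}(g)^{-1}\in K_Y$ by (R2).
So $K_Y$ acts on the contractible complex $\Phi$ with strict fundamental domain the simplex spanned by the $v_u$, $u\in X\sm Y$.
Hence $K_Y$ is the colimit of the groups $K_Y\cap A_{S\sm J}$, $\emptyset\ne J\subset X\sm Y$, which are known by induction.

It remains to see that each generator and each relation of the asserted presentation occurs in one of these groups.
Suppose that $w=w'$ is attached to $Y$, or that $\{k_w,k_{w'}\}$ has a finite label.
Then the irreducible components of $Y\cup\{w,w'\}$ containing $w$ or $w'$ have at most two elements.
So $X\sm Y\not\subset\{w,w'\}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2_2}]
By (R2), strictly decreasing chains of parabolic subgroups are finite, so it suffices to intersect two parabolic subgroups $P,P'$.
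By (R1) we may assume that they have the same type $Y\ne S$.
We argue by induction on $|S|$.
The reducible case follows by induction, and the case $|S|\le2$ from the description of $C(s^k)$.
Otherwise choose a triple $X\not\subset Y$.
Then $P$ and $P'$ fix vertices $v$ and $v'$ of $\Delta(S,X)$.
The group $P\cap P'$ fixes the geodesic between them, hence fixes simplices $\sigma_0=v,\sigma_1,\dots,\sigma_r=v'$ such that consecutive ones share a vertex.
So $P\cap P'$ is obtained by intersecting $P$ successively with the stabilizers of the $\sigma_i$ and with $P'$.
Each step takes place in a vertex stabilizer, so the result is parabolic by induction.

Finally, assume that $\pc(x^n)=A_Y$.
Then $x$ normalizes $A_Y$, so $x=ak$ with $a\in A_Y$ and $k\in K_Y$.
We get $k^n=1$, hence $k=1$.
\end{proof}

We will also use classical results on a free product $K=F(B)*K_1*\dots*K_r$, where $F(B)$ is free on a finite set $B$ and the $K_i$ are nontrivial, finitely generated, and possibly decomposable.
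An \emph{elementary automorphism} conjugates one $K_i$ by an element of $B$ or of another $K_j$, or multiplies one element of $B$ on the left or right by another one or by an element of some $K_j$, or inverts one element of $B$.
Let $\FR(K)$ be the group of automorphisms whose restriction to each $K_i$ is a conjugation by an element of $K$.

\begin{thm}[Fouxe-Rabinovitch \cite{FR}, Guirardel--Levitt \cite{GL1}]\label{thm2_5}
\leavevmode
\begin{itemize}
\item[(1)]
An automorphism of $K$ that maps each $K_i$ onto a conjugate of $K_i$ has the form $\tau\beta$, where $\tau$ is a product of elementary automorphisms, and $\beta$ fixes $B$ pointwise and preserves each $K_i$.
\item[(2)]
If each $K_i$ is of type $F_\infty$ with finitely generated center, then $\FR(K)$ is of type $F_\infty$.
\end{itemize}
\end{thm}

In (1), if the automorphism lies in $\FR(K)$, then $\beta$ is inner on each $K_i$.
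Part (2) is Brown's criterion \cite{Bro} applied to the spine of the relative outer space, or of Culler--Vogtmann space if $r=0$.
The image of $\FR(K)$ in $\Out(K)$ acts cocompactly on this contractible complex, with stabilizers commensurable to groups $\prod_i K_i^{n_i}/Z(K_i)$; see \cite[Section 5]{GL1} and \cite[Section 3.1.3]{GL2}.
By Theorem \ref{thm2_1}, part (2) applies when the $K_i$ are even Artin groups.
Recall also that type $F_\infty$ passes to and from finite index subgroups, and that, if $H$ is a normal subgroup of type $F_\infty$ of $G$, then $G$ is of type $F_\infty$ if and only if $G/H$ is.

\section{Heavy edges}\label{sec3}

Fix an integer $q\ge3$ divisible by all finite labels.
Let $\Aut_q(A)$ be the finite index subgroup of $\Aut(A)$ that acts trivially on $H_1(A;\Z/q\Z)$.
An automorphism is \emph{inner on} $Y\subset S$ if it agrees on $Y$ with some $\ad(g)$.
The phrase ``up to conjugation'' means after composing with an inner automorphism.

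\begin{thm}\label{thm3_1}
Let $\varphi\in\Aut_q(A)$ and let $E=\{s,t\}$ be a heavy edge.
Up to conjugation, $\varphi(s)=s\alpha$ and $\varphi(t)=t\beta$ with $\alpha,\beta\in Z(A_{\st_2(E)})$.
\end{thm}

\begin{corl}\label{corl3_2}
Let $\varphi\in\Aut_q(A)$ and let $\{s,t\}$ be an edge of $\Gamma$.
If $\varphi(s)$ is conjugate to $s$ and $\varphi(t)$ to $t$, then $\varphi$ is inner on $\{s,t\}$.
\end{corl}

\begin{proof}
If the edge is heavy, then $\alpha$ and $\beta$ vanish in $H_1(A)$, so they are trivial.
If $m_{s,t}=2$, we show by induction on $|S|$ that commuting conjugates $s',t'$ of $s,t$ are simultaneously conjugate to $s,t$.
This is clear if $s$ and $t$ lie in different irreducible components.
Otherwise we may assume that $S$ is irreducible, and then it contains a triple $X$.
The commuting elliptic elements $s',t'$ fix a common vertex of $\Delta(S,X)$, and we conclude by (R2) and induction.
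\end{proof}

The proof of Theorem \ref{thm3_1} requires a separate look at the affine type $\widetilde C_2$.

\begin{lem}\label{lem3_3}
Let $S=\{s_1,s_2,s_3\}$ with $m_{s_1,s_2}=m_{s_2,s_3}=4$ and $m_{s_1,s_3}=2$.
Assume that $\pc(x)=A$, and that some $g$ commutes with a power $x^n$, $n\ne0$, but not with $x$.
Then $\chi_{s_1}(x)=\chi_{s_3}(x)$.
\end{lem}

\begin{proof}
By Allcock \cite{All} (see also \cite{CC}), $A$ is the two-strand braid group of the plane with two punctures $o_1,o_3$.
Equivalently, it is the group of mapping classes of the sphere with marked points $o_1,o_3,\infty,y,y'$ that fix the first three.
Here $s_2$ is a half twist exchanging $y$ and $y'$, and for $i=1,3$ the number $\chi_{s_i}$ is the total winding number around $o_i$.

We use Nielsen--Thurston theory \cite{FM}.
The class $x^n$ has infinite order.
It is not pseudo-Anosov, since its centralizer would then be virtually cyclic and torsion free, hence abelian.
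So $g$ and $x$ preserve its nonempty canonical reduction system.
Each curve of this system bounds a disc with two marked points.
Two disjoint curves surround disjoint pairs, so $A$ cannot exchange them.
Hence $g$ and $x$ fix a curve $\gamma$.

If the pair surrounded by $\gamma$ contains $y$ or $y'$, then the stabilizer of $\gamma$ is $\Z\times F_2$, and $g$ commutes with $x$, a contradiction.
So the stabilizer is the two-strand braid group of a disc punctured at one of $o_1,o_3,\infty$.
In the first two cases it is conjugate to $A_{\{s_1,s_2\}}$ or $A_{\{s_2,s_3\}}$, which is excluded.
In the last case the winding numbers around $o_1$ and $o_3$ agree on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3_1}]
Let $m_{s,t}=2n$, $x=\varphi(st)$ and $a=\varphi(t)$, so that $a$ commutes with $x^n=\varphi(z_E)$.
By \cite[Theorem 2.1]{BP}, the second lower central quotient of $A_E$ is cyclic of order $n$, generated by $[s,t]$.
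Since $\varphi\in\Aut_q(A)$, it follows that $\rho_E(a)$ and $\rho_E(x)$ do not commute.
Up to conjugation, $\pc(x)=A_Y$ with $E\subset Y$.
By Theorem \ref{thm2_2} we have $C(x^n)\subset A_Y\times K_Y$, so $a'=\rho_Y(a)$ also commutes with $x^n$.

{\it Claim.} $E$ is an irreducible component of $Y$.

{\it Proof of the Claim.}
Otherwise $E$ lies in a triple $X\subset Y$, and $x$ is hyperbolic on $\Delta(Y,X)$.
The group $H=\langle a',x\rangle$ acts on the union $T\times\R$ of the axes of $x^n$, by translations on the second factor \cite[Theorem II.6.8]{BH}.
Since the complex has dimension $2$, $T$ is an $\R$-tree.

Suppose that $H$ fixes a point of $T$.
Then $[a',x]$ fixes a line pointwise, hence fixes an edge.
The type of an edge stabilizer does not contain $E$.
So $\rho_E([a',x])$ lies in a conjugate of $\langle s\rangle$ or $\langle t\rangle$ and is therefore trivial, a contradiction.

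Hence $T$ contains a line, $X$ is Euclidean, and $x^n$ translates a flat plane, which is necessarily a subcomplex.
By Lemma \ref{lem2_4}, $\rho_X(x)$ is hyperbolic on $\Delta(X,X)$, so it lies in no proper parabolic subgroup of $A_X$.
Lemma \ref{lem3_3}, applied to $\rho_X(x)$ and $\rho_X(a')$, gives $\chi_{s_1}(x)=\chi_{s_3}(x)$.
But exactly one of $s_1,s_3$ lies in $E$, and $x$ is homologous to $st$ modulo $q$.
This contradiction proves the Claim.

It follows that $\varphi(A_{\st_2(E)})=C(x^n)\subset N(A_E)=A_{\st_2(E)}$, and equality holds by (R4).
Let $\pi:A_{\st_2(E)}\to A_E/\langle z_E\rangle$ be the projection, with kernel $\langle z_E\rangle\times A_{E^\perp}$.
The group $\pi(\varphi(\ker\pi))$ centralizes the noncommuting elements $\pi(a)$ and $\pi(x)$, so it is trivial.
The same holds for $\varphi^{-1}$, so $\varphi$ induces an automorphism of $\Z*\Z/n\Z$.
By Theorem \ref{thm2_5}, up to conjugation it has the form $st\mapsto(st)^j$, $t\mapsto(st)^it^{\pm1}$.
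It is trivial on homology modulo $q$, so it is the identity.
Thus $\varphi(s)=s\alpha$ and $\varphi(t)=t\beta$ with $\alpha,\beta\in\ker\pi$.
Since $s,t,\varphi(s),\varphi(t)$ centralize $\ker\pi$, so do $\alpha$ and $\beta$.
\end{proof}

\section{Automorphisms that are inner on pairs}\label{sec4}

An automorphism $\varphi$ is \emph{conjugating} if $\varphi(s)$ is conjugate to $s$ for all $s\in S$.
It then preserves each $\ker\rho_Y$, so it induces a conjugating automorphism $\varphi_Y=\rho_Y\circ\varphi|_{A_Y}$ of $A_Y$.
If $\varphi$ is inner on a subset of $Y$, then so is $\varphi_Y$.

\begin{thm}\label{thm4_1}
A conjugating automorphism that is inner on every pair of elements of $S$ is inner.
\end{thm}

We prove it after three lemmas.

\begin{lem}\label{lem4_2}
Let $X$ be a triple.
Consider a geodesic triangle in $\Delta(S,X)$ with one corner of each type, such that the side opposite the corner of type $s$ consists of $s$-edges, for each $s\in X$.
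Then either it bounds a $2$-cell, or $X$ is Euclidean and it bounds a convex flat triangle with the same angles as a $2$-cell.
\end{lem}

\begin{proof}
At each corner the two sides define distinct vertices of the link.
So the angles of the triangle, hence those of its comparison triangle, are at least those of a $2$-cell.
In the Euclidean case all these angles are equal, and we apply the flat triangle lemma \cite[Proposition II.2.9]{BH}.
In the hyperbolic case, the sides of a triangle are decreasing functions of its angles, by the dual law of cosines.
So each side is a single edge, the angles are those of a $2$-cell, and the three edges bound a $2$-cell.
\end{proof}

\begin{lem}\label{lem4_3}
Let $Y\subset S$, $y\in S\sm Y$, and let $y'\in A_{S\sm Y}$ be a conjugate of $y$.
Assume that, for each $s\in Y$, some element of $C(s)$ conjugates $y$ to $y'$.
Then some element of $A_{Y^\perp}$ conjugates $y$ to $y'$.
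\end{lem}

\begin{proof}
If $y\in Y^\perp$, then $y'\in A_{Y^\perp}$ by Theorem \ref{thm2_1}(3), and we apply (R2).
So assume that $y\notin Y^\perp$.

We first treat the case $Y=\{s\}$, by induction on $|S|$.
Write $y'=gyg^{-1}$ with $g\in C(s)$.
If $\{s,y\}$ is an irreducible component of $S$, then $y'\in A_{\{s,y\}}\cap A_{S\sm s}$, so $y'=y$.
Otherwise choose a triple $X=\{s,y,u\}$.
The element $s$ fixes $v_y$ and $gv_u$, and $y'$ fixes $v_s$ and $gv_u$.
So Lemma \ref{lem4_2} applies to the triangle with corners $v_s,v_y,gv_u$.
The side $[v_s,v_y]$ is a single edge, hence the triangle bounds a $2$-cell $hA_{S\sm X}$ with $h\in A_{S\sm\{s,y\}}$.
Its $s$-edge is fixed by $s$, that is, $h^{-1}sh\in A_{S\sm\{y,u\}}$.
Replacing $h$ by $h\rho_{S\sm\{y,u\}}(h)^{-1}$, which represents the same cell, we may assume that $h$ commutes with $s$.
Then $h\in A_{s^\perp}$ by Theorem \ref{thm2_1}(3).
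Now $h^{-1}y'h\in A_{S\sm\{s,u\}}$, and we conclude by (R2) and induction.

In general we get $y'\in\bigcap_{s\in Y}A_{s^\perp\cup y}=A_{Y^\perp\cup y}$.
Choose $s\in Y$ with $m_{s,y}\ne2$, write $y'=hyh^{-1}$ with $h\in A_{s^\perp}$, and apply $\rho_{Y^\perp\cup y}$.
\end{proof}

\begin{lem}\label{lem4_4}
If a conjugating automorphism $\varphi$ is inner on each pair of a triple $X$, then it is inner on $X$.
\end{lem}

\begin{proof}
The fixed trees in $\Delta(S,X)$ of the three elements of $\varphi(X)$ meet pairwise, and form a triangle as in Lemma \ref{lem4_2}.

{\it Claim.} This triangle bounds a $2$-cell.

{\it Proof of the Claim.}
We may assume that $X=\{a,b,c\}$ with $m_{a,b}=m_{b,c}=4$ and $m_{a,c}=2$.
By Lemma \ref{lem2_4} it suffices to show that $\psi=\varphi_X$ is inner, so we work in $A_X$.
Up to conjugation $\psi(a)=a$.
By Theorem \ref{thm2_1}, $K_{\{a\}}$ is free on $c$ and $z_{\{a,b\}}a^{-2}$.
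Since $\psi$ is inner on $\{a,c\}$ and on $\{a,b\}$, it sends each of these two generators to a conjugate in $K_{\{a\}}$.
Such an automorphism of a free group of rank two is inner, so we may assume that $\psi$ fixes $a$, $c$ and $z_{\{a,b\}}$.
On $\{a,b\}$ it is then a conjugation by an element of $C(a)\cap C(z_{\{a,b\}})=\langle a,z_{\{a,b\}}\rangle$.
Hence $\psi=\ad(a^j)$ for some $j$, which proves the Claim.

Write $X=\{s,t,u\}$ with $m=m_{s,t}\ne2$.
Up to conjugation the $2$-cell is $A_{S\sm X}$, so $\varphi(y)\in A_{(S\sm X)\cup y}$ for each $y\in X$.
This cell defines an edge $e$ in the link $\Delta(S\sm u,\{s,t\})$ of $v_u$.
Each of $\varphi(s),\varphi(t)$ fixes one end of $e$ and no edge of the link.
We show that some $\gamma\in A_{S\sm X}$ conjugates $(s,t)$ to $(\varphi(s),\varphi(t))$.

If $m=\infty$, the link is a tree, in which each of these elements fixes a unique vertex.
So any conjugator in $A_{S\sm u}$ fixes $e$, as required.
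If $m<\infty$, the translates of $e$ by the prefixes of the two sides of the relation between $\varphi(s)$ and $\varphi(t)$ form a closed path of length $2m$ without backtracking.
By Lemma \ref{lem2_3} its edges have the form $\gamma he$, with $h\in A_{\{s,t\}}$ and a fixed $\gamma\in A_{S\sm X}$.
For the edge $\varphi(s)e$ we get $\gamma^{-1}\varphi(s)\gamma=hh'$ with $h\in\langle s\rangle$ and $h'\in A_{S\sm X}$.
Applying $\rho_{S\sm X}$ and $\chi_s$ gives $h'=1$ and $h=s$.
The same holds for $t$.

So we may assume that $\varphi$ fixes $s$ and $t$, while $\varphi(u)\in A_{S\sm\{s,t\}}$.
Lemma \ref{lem4_3} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4_1}]
We argue by induction on $|S|$, and may assume that $S$ is irreducible and contains a triple $X=\{s,t,u\}$.
By Lemma \ref{lem4_4} we may assume that $\varphi$ fixes $X$ pointwise.

Let $y\in U=S\sm X$.
Then $s,t,\varphi(y)$ have a common fixed point in $\Delta(S,X)$.
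If $\{s,t,y\}$ is irreducible, this follows from Lemma \ref{lem4_4}.
Otherwise one of the three elements commutes with the other two, and being elliptic it fixes a point of their nonempty common fixed set.
So $\varphi(y)$ fixes $v_u$, and likewise $v_s$ and $v_t$.
Thus $\varphi(y)\in A_U$, and by Lemma \ref{lem4_3} it is conjugate to $y$ under $A_{X^\perp}$.

By induction $\varphi|_{A_U}=\ad(a)$ with $a\in A_U$.
By the above, $a$ normalizes $A_{U\sm y}$ for each $y\in U\sm X^\perp$.
Let $U_0$ be an irreducible component of $U$ and $a_0=\rho_{U_0}(a)$.
For each $y\in U_0\sm X^\perp$, (R3) and (\ref{eq2_1}) give $a_0\in A_{U_0\sm y}Z(A_{U_0})$.
Hence $a_0\in A_{U_0\cap X^\perp}Z(A_{U_0})$: this is clear for a block, and otherwise the center is trivial and we use (R1).
So we can choose $a\in A_{X^\perp}$, and then $\varphi=\ad(a)$.
\end{proof}

\section{Conjugating automorphisms}\label{sec5}

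Let $\Lambda$ be a graph on $S$ containing $\Gamma$.
We denote by $G(\Lambda)$ the group of conjugating automorphisms that are inner on each edge of $\Lambda$.
A \emph{$\Lambda$-twist} is a twist whose set $D$ is a union of components of $\Lambda\sm\st_2(E)$.
The $\Lambda$-twists lie in $G(\Lambda)$, and they include the $\ad(s)$ for $s\in S$.
For $X\subset S$, let $\Lambda+X$ be the graph obtained by joining all pairs of elements of $X$.

\begin{thm}\label{thm5_1}
The group $G(\Lambda)$ is generated by the $\Lambda$-twists and is of type $F_\infty$.
\end{thm}

Corollary \ref{corl3_2} says that every conjugating automorphism lies in $G(\Gamma)$, so we obtain the following.

\begin{corl}\label{corl5_2}
The group of conjugating automorphisms of $A$ is generated by the twists and is of type $F_\infty$.
\end{corl}

A subset $Y$ is \emph{invariant} under $\varphi$ if $\varphi(A_Y)$ is conjugate to $A_Y$.
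For $Q\subset S$, let $\st_\Lambda(Q)$ be the union of $Q$ and its neighbors in $\Lambda$.

\begin{lem}\label{lem5_3}
Let $\varphi\in G(\Lambda)$.
\begin{itemize}
\item[(1)]
An intersection of invariant subsets is invariant.
\item[(2)]
If $Q$ is connected in $\Lambda$, then $\st_\Lambda(Q)$ is invariant.
\item[(3)]
$\varphi$ is inner on each invariant pair and on each clique of $\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\varphi_Y$ is surjective, $Y$ is invariant as soon as $\varphi(A_Y)$ lies in a conjugate of $A_Y$.
So (1) follows from (R1).
For (2), write $\varphi(s)=g_ssg_s^{-1}$.
If $s$ and $t$ are adjacent, then $g_sC(s)$ meets $g_tC(t)$.
As $C(s)\subset A_{\st(s)}$, all the $g_s$ with $s\in Q$ lie in one left coset of $A_{\st_\Lambda(Q)}$, and for $t$ adjacent to $Q$ we can choose $g_t$ in this coset too.

A conjugating automorphism of $A_{\{s,t\}}$ is inner, by Corollary \ref{corl3_2} or by the case of the free group of rank two.
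A maximal clique is the intersection of the stars of its vertices, so it is invariant, and Theorem \ref{thm4_1} applies to it.
This proves (3).
\end{proof}

\begin{lem}\label{lem5_4}
Let $E$ be a block and $\varphi$ a conjugating automorphism fixing $E$ pointwise.
Let $u=p_0,p_1,\dots,p_r=v$ be elements of $S\sm\st_2(E)$ such that $\varphi$ is inner on each pair $\{p_j,p_{j+1}\}$.
If $\varphi(u)=z_E^kuz_E^{-k}$ and $\varphi(v)=z_E^lvz_E^{-l}$, then $k=l$.
\end{lem}

\begin{proof}
Take a counterexample with $|S|$ minimal, and let $\Lambda$ consist of all the pairs on which $\varphi$ is inner.
Since we can replace $\varphi$ by any suitable $\varphi_Y$, we have $S=E\cup\{p_0,\dots,p_r\}$, and we may assume that the path is induced in $\Lambda$.
Both $u$ and $v$ are adjacent to all of $E$.
Each set $E\cup p_j$ is invariant: this is clear for $j=0,r$, and otherwise it is the intersection of $\st_\Lambda(\{p_0,\dots,p_{j-1}\})$ and $\st_\Lambda(\{p_{j+1},\dots,p_r\})$.

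Each $p_j$ has a neighbor in $E$.
Otherwise $\{p_{j-1},p_j,p_{j+1}\}=\st_\Lambda(p_j)$ is invariant, so $\varphi_{S\sm p_j}$ is inner on $\{p_{j-1},p_{j+1}\}$, against minimality.
Moreover $p_j$ and $p_{j+1}$ have a common neighbor in $E$.
Indeed, if $s$ is the only neighbor of $p_j$ in $E$, then $\{s,p_{j+1}\}=\st_\Lambda(p_j)\cap(E\cup p_{j+1})$ is invariant, hence is an edge.

For $s\in E$ define a homomorphism $\eta_s$ on $C(s)$ as follows.
If $E=\{s,t\}$ has label $2n$, then $\eta_s=\chi_t/n$.
If $E=\{s\}$, then $\eta_s=\chi_s-\sum_t\chi_t$, the sum being over the heavy edges $\{s,t\}$.
We have $\eta_s(z_E)=1$, and $\eta_s(z_{E'})=0$ for every other block with $s\in\st_2(E')$.
By Theorem \ref{thm2_1}, $\eta_s$ vanishes on $C(s)\cap C(p_j)$, and its restriction to $C(A_E)$ does not depend on $s$.

If $p_j$ is adjacent to $s\in E$, write $\varphi(p_j)=gp_jg^{-1}$ with $g\in C(s)$, and call $\eta_s(g)$ the \emph{height} of $p_j$.
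It does not depend on $g$.
Nor does it depend on $s$, because $\varphi$ is inner on $E\cup p_j$ when this set is a clique.
Since $\varphi$ is inner on some clique $\{s,p_j,p_{j+1}\}$, consecutive vertices have the same height.
The heights of $u$ and $v$ are $k$ and $l$, so $k=l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5_1}]
We argue by induction on $|S|$, then on the number of non-edges of $\Lambda$.
If $\Lambda$ is complete, then $G=G(\Lambda)$ is $A/Z(A)$ by Theorem \ref{thm4_1}, and we are done.
Otherwise let $X$ be minimal among the $G$-invariant subsets that are not cliques of $\Lambda$.
By (R3), restriction defines a homomorphism $G\to\Out(A_X)$, and its kernel is $G(\Lambda+X)$.
By induction it suffices to show that its image is of type $F_\infty$ and is generated by images of $\Lambda$-twists.

For $x\in X$, the invariant set $X\cap\st_\Lambda(x)$ is either $X$ or a clique.
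Let $Y$ be the set of $x$ for which it is $X$.
Then $X\sm Y$ is a disjoint union of cliques $X_1,\dots,X_k$ with no edge between them, and $k\ge2$.
The sets $Y_i=Y\cup X_i$ are cliques.
The word ``attached'' and the symbols $E_w$, $k_w$ now refer to $Y$.
By Theorem \ref{thm2_1}, the centralizer of $A_Y$ in $A_X$ is $Z(A_Y)\times K$, where $K=K_1*\dots*K_k$ and $K_i$ is generated by the $k_w$ with $w\in X_i$ attached.
Some $K_i$ may be trivial.

Let $\Omega$ be the group of automorphisms of $A_X$ that fix $Y$ pointwise and are inner on each $Y_i$.
An element of $\Omega$ acts on $Y_i$ as $\ad(g_i)$, with $g_i\in Z(A_Y)\times K$.
By Lemma \ref{lem5_3}, each $\varphi\in G$ restricts, up to conjugation, to an element of $\Omega$.
Let $\Omega_0$ be the central, finitely generated subgroup of $\Omega$ defined by $g_i\in Z(A_Y)$ for all $i$.
For $w\in X\sm Y$ attached, let $\tau_{w,j}\in\Omega$ conjugate $X_j$ by $z_{E_w}$ and fix the rest of $X$.

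{\it Claim 1.}
$\Omega$ is of type $F_\infty$ and is generated by $\Omega_0$ and the $\tau_{w,j}$.
If $k=2$, then up to conjugation each element of $\Omega$ has $g_1\in K_1$ and $g_2\in Z(A_Y)K_2$.

{\it Proof of Claim 1.}
Restriction to $K$ maps $\Omega$ to $\FR(K)$, and the images of the $\tau_{w,j}$ generate $\FR(K)$ by Theorem \ref{thm2_5}.
The kernel is given by the tuples with $g_i\in Z(A_Y)\times Z(K_i)$ if $K_i\ne1$, and $g_i\in Z(A_Y)\times K$ arbitrary if $K_i=1$.
It lies in the subgroup generated by $\Omega_0$ and the $\tau_{w,j}$.
It is the quotient of the direct product of these groups by $\prod_iZ(A_{Y_i})$, so it is of type $F_\infty$.
If $k=2$, the automorphisms of the stated form are a subgroup, which contains each generator up to conjugation, because $\tau_{w,1}\tau_{w,2}=\ad(z_{E_w})$.
This proves Claim 1.

{\it Claim 2.}
Let $w\in X\sm Y$ be such that $X\sm w$ is not a clique.
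Then $w$ is attached, and no path in $\Lambda\sm\st_2(E_w)$ joins two different sets $X_i$.

{\it Proof of Claim 2.}
If $w$ were not attached, all the $g_i$ would lie in $A_{X\sm w}$, so $X\sm w$ would be $G$-invariant, against minimality.
Suppose now that there is a path as in the statement, and take a shortest one, $u,p_1,\dots,p_r,v$.
Then $r\ge1$, and $P=\{p_1,\dots,p_r\}$ is disjoint from $X$.
The invariant set $X\cap\st_\Lambda(P)$ contains $u$ and $v$, so it is $X$.
Let $\varphi\in G$ restrict to an element $(g_i)$ of $\Omega$.

Assume first that $r=1$, so that $p=p_1$ is adjacent to all of $X$.
There is $y\in E_w$ with $m_{p,y}\ne2$, and $X\sm y$ is not a clique.
The automorphism $\psi=\varphi_{X\cup p}$ is inner on each clique $Y_i\cup p$.
No element of $X\sm Y_i$ is attached to $Y_i$, so the centralizer of $A_{Y_i}$ in $A_{X\cup p}$ lies in $A_{Y_i\cup p}$.
By (\ref{eq2_1}) we can thus change each $g_i$ by an element of $Z(A_{Y_i})$ so that $\psi(p)=g_ipg_i^{-1}$.
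Then $g_1^{-1}g_i\in C(p)\cap A_X\subset A_{X\sm y}$ by Theorem \ref{thm2_1}(3).
So $X\sm y$ is $G$-invariant, a contradiction.

Assume now that $r\ge2$.
The invariant set $X\cap\st_\Lambda(P\sm p_r)$ contains $u$ but not $v$, so it is a clique and lies in one $Y_i$.
The same holds with the two ends exchanged.
Hence $k=2$.
Reversing the path if needed, we may assume that $u,w\in X_1$, and then $|X_1|\ge2$.
The vertex $p=p_1$ is adjacent to all of $X_1$ and to none of $X_2$, and no other element of $P$ is adjacent to $X_1$.
By Claim 1 we may assume that $g_1\in K_1$ and $g_2\in Z(A_Y)K_2$.

We observe that $A_Y$ is abelian.
Indeed, let $Y'$ be an irreducible component of $Y$ with at least two elements.
All elements of $X_1$ are attached, so they commute with $Y'$.
We can thus remove the $Z(A_{Y'})$-part of $g_2$ by a conjugation, without changing the action on $Y_1$.
This shows that $X\sm Y'$ is $G$-invariant, against minimality.

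Let $\psi=\varphi_{X\cup P}$.
In the graph induced on $X\cup P$, the sets $U_1=Y_1\cup p$ and $U_2=Y_2\cup P$ are the stars of the connected sets $X_1$ and $X_2\cup(P\sm p)$.
So they are $\psi$-invariant.
Consider the Bass--Serre tree of
\[
A_{X\cup P}=A_{U_1}*_{A_{Y\cup p}}A_{U_2}\,.
\]
The element $\psi(u)\in A_{U_1}$ fixes no edge, so the vertex stabilizer $\psi(A_{U_1})$ is $A_{U_1}$.
Likewise $\psi(A_{U_2})=A_{U_2}$, and so $\psi$ preserves $A_{Y\cup p}$.

By induction on $|S|$, the restriction of $\psi$ to $A_{Y\cup p}$ is a product of twists.
These are inner, because for each block $E\subset Y\cup p$ the complement of $\st_2(E)$ in $Y\cup p$ lies in $\{p\}$ or in $Y$.
By (\ref{eq2_1}) this restriction is $\ad(a)$ with $a\in A_Y$.
Now $\psi$ is inner on all pairs in $U_1$.
By Theorem \ref{thm4_1} and (\ref{eq2_1}), it acts on $U_1$ as $\ad(g_1\zeta)$ with $\zeta\in Z(A_{Y_1})$.

The element $h=a^{-1}g_1\zeta$ of $A_{Y_1}$ commutes with $p$ and with $Y$.
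We apply Theorem \ref{thm2_1}(3).
If $m_{p,w}\ne2$, it gives $h\in A_{Y_1\sm w}$.
Otherwise $E_w=\{s,w\}$ with $s\in Y$ and $m_{p,s}\ne2$, so $h\in A_{Y_1\sm s}\cap C(s)$, and again $h\in A_{Y_1\sm w}$.
Since $\varphi$ acts on $Y_1$ as $\ad(ah)$ and preserves $A_{Y_2}$, the set $X\sm w$ is $G$-invariant.
This contradiction proves Claim 2.

{\it End of the proof.}
Each $\tau_{w,j}$ is the restriction of a $\Lambda$-twist.
If $X\sm w$ is not a clique, this follows from Claim 2, by taking for $D$ the component that contains $X_j\sm\st_2(E_w)$, if this clique is nonempty.
Otherwise $k=2$ and $\{w\}$ is one of the $X_i$, so $z_{E_w}$ is central in $A_{Y_i}$, and $\tau_{w,j}$ is trivial or equal to $\ad(z_{E_w})$.

Let $\Omega'\subset\Omega$ be the subgroup of restrictions of elements of $G$.
By Claim 1, $\Omega=\Omega'\Omega_0$, so $\Omega'$ is of type $F_\infty$.
The image of $G$ in $\Out(A_X)$ is the quotient of $\Omega'$ by $(Z(A_Y)\times K)/Z(A_X)$, so it is of type $F_\infty$ too.

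It remains to consider $\varphi\in G$ restricting to an element $(g_i)$ of $\Omega_0$.
Let $z_E$ be a basis element of $Z(A_Y)$ and $n_i$ its exponent in $g_i$.
If a path $P$ in $\Lambda\sm\st_2(E)$ joins $X_i$ to $X_j$, then Lemma \ref{lem5_4}, applied to $\varphi_{E\cup P}$, gives $n_i=n_j$.
So $\varphi$ agrees on $X$ with a product of $\Lambda$-twists.
\end{proof}

\section{Generators and finiteness properties of $\Aut(A)$}\label{sec6}

We can now state the main results.

\begin{thm}\label{thm6_1}
The subgroup of $\Aut(A)$ generated by the twists, the transvections and the locally central automorphisms contains $\Aut_q(A)$.
In particular it has finite index.
\end{thm}

\begin{thm}\label{thm6_2}
The groups $\Aut(A)$ and $\Out(A)$ are of type $F_\infty$.
\end{thm}

\begin{corl}\label{corl6_3}
The group $\Out(A)$ is finite if and only if the following three conditions hold.
\begin{itemize}
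\item[(1)]
For each block $E$, the graph $\Gamma\sm\st_2(E)$ is connected or empty.
\item[(2)]
If $E$ is a block and $s\notin E$, then $\st(s)\not\subset\st_2(E)$, and moreover $\lk(s)\not\subset\st_2(E)$ when $s$ is light.
\item[(3)]
No heavy edge $E=\{s,t\}$ satisfies $\st(s)=\st(t)=\st_2(E)$.
\end{itemize}
\end{corl}

Set $Z_s=Z(A_{\st(s)})$.
This group is free abelian on the $z_E$ such that $\st(s)\subset\st_2(E)$, and it embeds in $\Z^S$.
Let $\fa$ be the set of endomorphisms of $\Z^S$ that send each $s$ into the image of $Z_s$.

\begin{lem}\label{lem6_4}
For any choice of elements $\alpha_s\in Z_s$, the map $s\mapsto s\alpha_s$ defines an endomorphism of $A$.
The set $\fa$ is closed under products, and the action on $H_1(A)$ identifies the locally central automorphisms with the arithmetic group $(1+\fa)\cap\GL(\Z^S)$.
\end{lem}

\begin{proof}
Let $s,t$ be adjacent.
If $\st(t)\subset\st_2(E)$, then $s\in\st_2(E)$, so $E\subset\st(s)$.
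Hence $Z_t\subset A_{\st(s)}$.
So $\alpha_s$ and $\alpha_t$ commute with $s$, with $t$ and with each other, and we get an endomorphism $\lambda$.
If $z_E\in Z_s$ and $w\in E$, then $\st(s)\subset\st(w)$, so $Z_w\subset Z_s$.
Hence $\lambda(Z_s)\subset Z_s$.
These endomorphisms therefore form a monoid, which maps isomorphically onto $1+\fa$, and $\fa$ is closed under products.

If $f\in\fa$ and $1+f\in\GL(\Z^S)$, then $(1+f)^{-1}$ is an integer polynomial in $f$, so $(1+f)^{-1}=1-f(1+f)^{-1}\in1+\fa$.
Finally, $(1+\fa)\cap\GL(\Z^S)$ contains a congruence subgroup of the group of integer points of the algebraic group of invertible elements of $1+\fa\otimes\Q$.
\end{proof}

Call a light vertex $s$ \emph{free} if there is a block $E\ne\{s\}$ with $\lk(s)\subset\st_2(E)$ and $E\not\subset\lk(s)$.
Equivalently, $K_{\lk(s)}\ne\langle s\rangle$.
Let $W_0$ be the set of all vertices that are not free.
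Observe that
\begin{equation}\label{eq6_1}
\text{if $s\ne w$ and $\st(s)\subset\st(w)$, then $w\in W_0$.}
\end{equation}
Indeed, if a block $E$ witnessed that $w$ is free, we would have $s\in\st_2(E)$, hence $E\subset\st(s)\sm w\subset\lk(w)$.
In particular $Z_s\subset A_{W_0}$ for $s\in W_0$.

We will repeatedly use the following remark.
Let $A$ act without inversion on a tree whose edge stabilizers are conjugate to $A_L$, and let $g$ be hyperbolic.
Then $C(g)$ acts on the axis of $g$ by translations, and the kernel fixes an edge.
Hence
\begin{equation}\label{eq6_2}
\text{the image of $C(g)$ in $(\Z/q\Z)^{S\sm L}$ is cyclic.}
\end{equation}

\begin{lem}\label{lem6_5}
Let $\varphi\in\Aut_q(A)$ and $s\in S$.
If $s\in W_0$, then $\varphi(s)$ is conjugate to an element of $sZ_s$.
If $s$ is free, then $\lk(s)$ is invariant under $\varphi$.
\end{lem}

\begin{proof}
Suppose first that $s$ lies on a heavy edge $E=\{s,t\}$.
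By Theorem \ref{thm3_1} we may assume that $\varphi(s)=s\alpha$, where $\alpha\in Z(A_{\st_2(E)})$.
Write $\alpha$ in the basis of Theorem \ref{thm2_1}(1), and let $V$ be the union of the blocks that occur.
We have to show that $\alpha$ commutes with each $u\in\lk(s)\sm t$.

If $E'=\{s,u\}$ is heavy, Theorem \ref{thm3_1} for $E'$ shows that the homology class of $\alpha$ is supported in $\st_2(E')$.
Since $t\notin\st_2(E')$, we get $V\subset E^\perp\cap\st_2(E')\subset E'^\perp$, as required.
If $m_{s,u}=2$, then $\varphi(u)$ commutes with $s\alpha$.
By (\ref{eq2_2}), applied to the set $V\cup s$, it commutes with each $z_{E'}$ occurring in $\alpha$.
If $u\notin\st_2(E')$, then by Theorem \ref{thm2_1} the values of $\chi_u$ on $C(z_{E'})$ are all divisible by some divisor $n\ge2$ of $q$.
This is impossible, as $\chi_u(\varphi(u))\equiv1$ modulo $q$.
So $u$ commutes with $\alpha$.

Suppose now that $s$ is light, and let $L=\lk(s)$, so that $C(s)=A_L\times\langle s\rangle$.
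The group $A$ is an HNN extension over $A_L$ with stable letter $s$, and $g=\varphi(s)$ is hyperbolic on the corresponding tree.
The pointwise stabilizer $R$ of its axis is parabolic by Theorem \ref{thm2_2}, and lies in a conjugate of $A_L$.
The group $C(g)$ is generated by a subgroup of $R$ and one further element, and its image in homology modulo $q$ is $(\Z/q\Z)^{L\cup s}$.
So $R$ has type $L$.
Up to conjugation $R=A_L$, and then $C(g)\subset N(A_L)$.

If $s$ is not free, then $N(A_L)=C(s)$, so $\varphi(C(s))=C(s)$ by (R4).
Hence $\varphi(s)$ lies in the center $Z_s=sZ_s$ of $C(s)$.
If $s$ is free, witnessed by $E$, then for $u\in L$ the group $C(u)$ contains $s$ and $z_E$.
By (\ref{eq6_2}), $\varphi(u)$ is elliptic.
It commutes with $g$, so it fixes the axis pointwise.
Thus $\varphi(A_L)\subset A_L$, and we apply (R4).
\end{proof}

Partition the free vertices into classes $B_1,\dots,B_N$ according to their links, numbered so that the sizes of the links do not increase.
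Set $W_j=W_0\cup B_1\cup\dots\cup B_j$.
Let $W$ be one of the $W_j$, and let $\Lambda$ be obtained from $\Gamma$ by adding edges with both ends in $W$.
Let $G(W,\Lambda)$ be the group of all $\varphi\in\Aut_q(A)$ that send each element of $W$ to a conjugate of itself and are inner on each edge of $\Lambda$ contained in $W$.
For the edges of $\Gamma$ the last condition is automatic, by Corollary \ref{corl3_2}.
Let $\EE(W,\Lambda)$ be the group generated by the $\Lambda$-twists, and by the transvections and inversions of the vertices outside $W$.
Note that $\EE(W,\Lambda)\cap\Aut_q(A)\subset G(W,\Lambda)$.

\begin{prop}\label{prop6_6}
The group $G(W,\Lambda)$ is contained in $\EE(W,\Lambda)$ and is of type $F_\infty$.
\end{prop}

\begin{proof}
We argue by descending induction on $W$, then by induction on the number of non-edges of $\Lambda$.
The case $W=S$ is Theorem \ref{thm5_1}.
So let $W=W_{j-1}$, $B=B_j$ and $G=G(W,\Lambda)$.
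Let $L$ be the common link of the elements of $B$, and let $D_1,\dots,D_r$ be the components of $\Lambda\sm(L\cup B)$.
The word ``attached'' now refers to $L$.
By Theorem \ref{thm2_1},
\[
C(A_L)=Z(A_L)\times K\,,\qquad K=F(B)*K_1*\dots*K_r\,,
\]
where $K_i$ is generated by the $k_w$ with $w\in D_i$ attached.
From now on we only consider the indices $i$ with $K_i\ne1$.
By Lemma \ref{lem6_5}, each $\varphi\in G$ preserves $A_L$ up to conjugation.
It then induces an automorphism $\bar\varphi$ of $K\simeq C(A_L)/Z(A_L)$.

{\it Claim 1.} $\bar\varphi(K_i)$ is conjugate to $K_i$ in $K$.

{\it Proof of Claim 1.}
Decompose $A$ as a graph of groups with a central vertex group $A_L$, one loop for each element of $B$, and one terminal vertex group $A_{L\cup D}$ for each component $D$ of $\Lambda\sm(L\cup B)$.
All edge groups are $A_L$.
Let $T$ be the Bass--Serre tree, and let $w\in D_i$.
We check that $\varphi(w)$ is elliptic.
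This is clear if $w\in W$.
Otherwise $w$ is light, and $\lk(w)\ne L$.
If $\lk(w)\subset L$, then $D_i=\{w\}$ and $K_i=1$, which is excluded.
So $w$ commutes with another vertex outside $L$, and (\ref{eq6_2}) applies.

Since $\chi_w(\varphi(w))\ne0$, the element $\varphi(w)$ fixes a unique vertex, whose stabilizer is conjugate to $A_{L\cup D_i}$.
If $w,w'\in D_i$ are adjacent in $\Lambda$, then they commute or $\varphi$ is inner on $\{w,w'\}$, so the two vertices coincide.
Thus we get one vertex $o$ for all of $D_i$.

If $w\in D_i$ is attached, then $\varphi(z_{E_w})$ commutes with $\varphi(w)$, so it fixes $o$.
It fixes no edge, and it centralizes $A_L$, so $A_L$ fixes $o$ as well.
By (R2) the stabilizer of $o$ is $gA_{L\cup D_i}g^{-1}$ with $g\in K$.
Hence $\bar\varphi(K_i)\subset gK_ig^{-1}$.
The same holds for $\varphi^{-1}$, and $K_i$ is malnormal, so we have equality.
This proves Claim 1.

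{\it Claim 2.} $G\subset\EE(W,\Lambda)$.

{\it Proof of Claim 2.}
The conjugation of $K_i$ by a generator $k_w$ of $K$ is induced by the $\Lambda$-twist that conjugates $D_i\sm\st_2(E_w)$ by $z_{E_w}$.
The multiplication of $s\in B$ by a generator $k_w\ne s$ is induced by a transvection of $s$, and the inversion of $s$ is induced by an inversion.
Let $\mathcal F\subset\EE(W,\Lambda)$ be the group generated by these automorphisms and by the transvections $s\mapsto sz_E$ with $s\in B$ and $z_E\in Z(A_L)$.
It fixes $L$ pointwise and maps onto $\FR(K)$.

Let $\varphi\in G$ preserve $A_L$.
By Claim 1 and Theorem \ref{thm2_5}, there is $\tau\in\mathcal F$ such that $\tau^{-1}\varphi(s)\in sZ(A_L)$ for all $s\in B$.
Using the last transvections, we can arrange that $\tau(s)=\varphi(s)$ for all $s\in B$.
Since $\tau$ sends every other generator to a conjugate of itself, $\tau\in\Aut_q(A)$.
So $\tau^{-1}\varphi\in G(W\cup B,\Lambda)$, and Claim 2 follows by induction.

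{\it End of the proof.}
Let $X_0$ be the union of the irreducible components of $L$ that are blocks.
Let $X_i$ be the union of $X_0$ and the attached elements of $D_i$, and let $X=B\cup X_0\cup\bigcup_iX_i$.
We have $X\sm B\subset W$.
For $X_0$ this follows from (\ref{eq6_1}), and an attached vertex outside $B$ is heavy or has a link strictly larger than $L$.
The centralizer of $A_{X_0}$ in $A_X$ is $Z(A_L)\times K$.

Let $\varphi\in G$ preserve $A_L$.
For each block $E\subset W$, $\varphi$ is inner on $E$, so $\varphi(A_E)=\pc(\varphi(z_E))$.
By Claim 1 and (R4), it follows that each $X_i$ is invariant and that $\varphi(A_X)=A_X$.
Moreover $\varphi$ fixes $Z(A_L)$ pointwise, since it preserves this group and the homology classes of its elements.
So $\varphi$ preserves $A_E$ for each component $E$ of $X_0$, and after a conjugation by an element of $A_{X_0}$ it fixes $X_0$ pointwise.

Suppose that some $X_i$ is not a clique of $\Lambda$.
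By Theorem \ref{thm4_1}, the kernel of $G\to\Out(A_{X_i})$ is $G(W,\Lambda+X_i)$, which is of type $F_\infty$ by induction.
The transvections and inversions in the definition of $\EE(W,\Lambda)$ fix $X_i$ pointwise.
So, by Claim 2, $G$ has the same image as its subgroup $G(\Lambda)$.
This image is $G(\Lambda)/G(\Lambda+X_i)$, which is of type $F_\infty$ by Theorem \ref{thm5_1}, and we are done.

Suppose now that all the $X_i$ are cliques, so that $G$ is inner on each of them.
The kernel of $G\to\Out(A_X)$ is $G(W\cup B,\Lambda+X)$, which is of type $F_\infty$ by induction.
Let $\Omega'$ be the group of restrictions to $A_X$ of the elements of $G$ that preserve $A_X$ and fix $X_0$ pointwise.
Its elements act on $X_i$ as $\ad(g_i)$ with $g_i\in Z(A_L)\times K$, so $\Omega'$ maps to $\FR(K)$.
The image has finite index, because it contains that of $\mathcal F\cap\Aut_q(A)$.
An element of the kernel has $g_i\in Z(A_L)\times Z(K_i)$ and multiplies each $s\in B$ by an element of $Z(A_L)$, so the kernel is finitely generated and abelian.
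Hence $\Omega'$ is of type $F_\infty$.
So is its quotient by $(Z(A_L)\times K)/Z(A_X)$, which is the image of $G$ in $\Out(A_X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm6_1} and \ref{thm6_2}]
Let $\varphi\in\Aut_q(A)$.
By Lemma \ref{lem6_5}, for $s\in W_0$ the element $\varphi(s)$ is conjugate to $s\alpha_s$ with $\alpha_s\in Z_s\subset A_{W_0}$.
So $\Aut_q(A)$ acts on $\Z^{W_0}$, and the kernel of this action is $G(W_0,\Gamma)$.
Let $\lambda$ send $s$ to $s\alpha_s$ for $s\in W_0$ and fix the free vertices.
It is invertible on homology, so by Lemma \ref{lem6_4} it is a locally central automorphism.
We have $\lambda^{-1}\varphi\in G(W_0,\Gamma)$, and Theorem \ref{thm6_1} follows from Proposition \ref{prop6_6}.

Let $\fa_0\subset\fa$ be the subring of endomorphisms that vanish on the free vertices.
By the above, $\Aut_q(A)/G(W_0,\Gamma)$ is the level $q$ congruence subgroup of $(1+\fa_0)\cap\GL(\Z^S)$.
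This group is arithmetic, as in Lemma \ref{lem6_4}, so it is of type $F_\infty$ by Borel--Serre \cite{BS}.
By Proposition \ref{prop6_6}, $\Aut_q(A)$ is of type $F_\infty$.
Hence so is $\Aut(A)$, and so is its quotient $\Out(A)$ by $A/Z(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corl6_3}]
Suppose that (1) fails, and consider the twist of one component.
No nontrivial power of it is inner, by Lemma \ref{lem5_4} with $r=1$, applied to a vertex of this component and a vertex of another one.
If (2) fails, then $s\mapsto sz_E$ defines an automorphism of infinite order on $H_1(A)$.
If (3) fails, the same is true of $s\mapsto sz_E$, $t\mapsto tz_E^{-1}$.

Conversely, assume the three conditions.
Then the twists are inner and there is no transvection.
Each $Z_s$ is trivial or generated by one element $z_E$ with $s\in E$, and if $E=\{s,t\}$ then $Z_t$ is trivial.
So the matrix of a locally central automorphism is triangular and is determined by its diagonal entries, which are $\pm1$.
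These automorphisms thus form a finite group, and we apply Theorem \ref{thm6_1}.
\end{proof}

\section{Two examples}\label{sec7}

Let $M_0$ and $N_0$ be the Coxeter matrices of rank three with labels $6,10,2$ and $2,30,2$, respectively.
Their Artin groups have isomorphic truncated Lie algebras \cite[Section 6]{BP}, but very different automorphism groups.
The matrix $M_0$ satisfies the conditions of Corollary \ref{corl6_3}, so $\Out(A[M_0])$ is finite.
For $N_0$, the twists are inner, the transvections are locally central, and each $Z_s$ is the center $\Z^2$ of the group.
By Theorem \ref{thm6_1} and Lemma \ref{lem6_4}, $\Out(A[N_0])$ is virtually an extension of a finite index subgroup of $\GL_2(\Z)$ by $\Z^2$.

The second example shows why Theorem \ref{thm6_1} involves a whole arithmetic group.
Let $A=A_E\times A_{E'}$, where $E$ and $E'$ are heavy edges with label $6$.
There is no transvection, and all twists are inner.
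By Lemma \ref{lem6_4}, the image of $\Aut(A)$ in $\GL(Z(A))=\GL_2(\Z)$ contains the congruence subgroup of level $3$.
On the other hand, the automorphisms that multiply one generator of a factor by the central generator of the other factor act on $Z(A)$ by
\[
\begin{pmatrix}1&3\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\3&1\end{pmatrix},
\]
and these two matrices generate a subgroup of infinite index.
So, unlike in the right-angled case, such moves do not suffice even virtually.
The pseudo-twists of special groups introduced by Fioravanti \cite{Fio1} play a similar role.

\end{document}
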